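# Estimating quantum entropy is almost as hard as tomography when entanglement is limited

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that estimating the spectrum or the von Neumann entropy of a $d$-dimensional state to constant accuracy with adaptive single-copy measurements requires $\Omega(d^3/\log^5 d)$ copies. The best previous lower bounds were subquadratic. For the spectrum, our bound matches the algorithm of Bakshi, Singh and Tan at every small accuracy up to one factor of $\log d$, which proves their optimality conjecture up to that factor. For joint measurements on $t\le d^2$ copies, we show that spectrum estimation needs $\widetilde\Theta(d^3/(\sqrt t\,\varepsilon^2))$ copies, as tomography does. We also determine the dimension exponent of single-copy Rényi entropy estimation for all noninteger orders, and the rate $\Theta(d^{3-2/(\alpha-1)})$ for integer orders $\alpha\ge3$.

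## 1. Introduction

Let $S_\alpha(\rho)=\frac1{1-\alpha}\log\operatorname{tr}\rho^\alpha$, and let $S_1$ be the von Neumann entropy. Entropies are to be estimated to additive error $\varepsilon$, and the sorted spectrum to total variation error $\varepsilon$, with success probability $2/3$.

A *$t$-copy protocol* repeatedly applies an arbitrary POVM to at most $t$ fresh copies of $\rho$. It chooses each POVM adaptively and keeps only classical information between rounds. The total number of copies is $n$. The case $t=1$ is called *single-copy*.

### Previous results

For classical distributions, Wang [Wan26a] completed the sample complexity of Rényi entropy estimation begun in [AOST17].

With unrestricted quantum measurements, the spectrum and the von Neumann entropy need $\Theta(d^2/\log^4d)$ copies at constant accuracy [Wan26b, BST26, CGW26]; see also [FOW26]. Rényi entropies are settled up to logarithms [AISW20, Wan26b, CW26].

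For single-copy protocols a polynomial gap remained. Improving on [PTTW26], Bakshi, Singh and Tan [BST26] estimate the spectrum with
$$O\big(d^3\min\{(\varepsilon\log d)^{-2},(\varepsilon\log d)^{-4}\}\big)\tag{1}$$
copies. They conjecture that this is optimal among adaptive protocols. The best lower bound was the unrestricted one, which is smaller by a factor of $d$. The single-copy problem is also raised in [FOW26].

For $S_\alpha$ with integer $\alpha\ge3$ and constant accuracy, the best bounds I know are $\Omega(d^{2-2/\alpha})$ [AISW20] and $O(d^{3-2/\alpha})$ [PTTW26]. The latter paper asks whether its bound is tight. Related work treats single-copy estimation of purity [LW26] and of the moments themselves [Liu26].

### New results

Throughout, $\alpha$ is fixed, $d$ is sufficiently large, and $0<\varepsilon\le\varepsilon_0$. The positive constants $c,C,\varepsilon_0$ depend only on $\alpha$.

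**Theorem 1 (single copies).**

(a) Single-copy spectrum estimation requires
$$n\ge \frac{c\,d^3}{\log d}\min\{(\varepsilon\log d)^{-2},(\varepsilon\log d)^{-4}\}.$$

(b) Let $\alpha=1$ or let $\alpha>0$ be a noninteger, and put $\gamma=\max\{1,1/\alpha\}$. Single-copy estimation of $S_\alpha$ requires
$$n\ge\frac{c\,d^{2+\gamma}}{\varepsilon^{1/\alpha}\log^3d+\varepsilon^{2/\alpha}\log^5d}.$$

**Theorem 2 (limited entanglement).** For $1\le t\le d^2$, spectrum estimation by a $t$-copy protocol requires
$$n\ge \frac{d^3}{\sqrt t\,\varepsilon^2\log^C(d/\varepsilon)}.$$
For $\alpha=1$ or noninteger $\alpha>1$, estimating $S_\alpha$ to error $\varepsilon_0$ requires $n\ge d^3/(\sqrt t\log^Cd)$.

In this range of $t$, full tomography takes $\Theta(d^3/(\sqrt t\,\varepsilon^2))$ copies [PSW26, KLMR26]. So Theorem 2 is tight up to logarithms for the spectrum and, by Fannes' inequality, for $S_1$.

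**Theorem 3 (integer orders).** For an integer $\alpha\ge3$ and $d^{-1/2}\le\varepsilon\le\varepsilon_0$, the single-copy complexity of estimating $S_\alpha$ is
$$\Theta\big(d^3(\varepsilon d)^{-2/(\alpha-1)}\big).$$

At constant accuracy, the exponents of $d$ are as follows.

| Order | Classical | Unrestricted quantum | Single-copy (this paper) |
|---|---|---|---|
| $0<\alpha<1$ | $1/\alpha$ | $1+1/\alpha$ | $2+1/\alpha$ |
| $\alpha=1$ or noninteger $\alpha>1$ | $1$ | $2$ | $3$ |
| integer $\alpha\ge3$ | $1-1/\alpha$ | $2-2/\alpha$ | $3-2/(\alpha-1)$ |

The single-copy upper bounds in the first two rows follow from tomography.

- For $\alpha\ge 1$, operator-norm error $c/(d\log d)$ suffices, and it costs $\widetilde O(d^3)$ copies [GKKT20].
- For $\alpha<1$, infidelity $\delta$ costs $\widetilde O(d^3/\delta)$ copies [CHLLS23]. The sorted spectra then satisfy $\|\sqrt x-\sqrt{\hat x}\|_{2\alpha}\le d^{1/(2\alpha)-1/2}\sqrt{2\delta}$. Since $\operatorname{tr}\rho^\alpha\ge1$, it suffices to take $\delta=cd^{1-1/\alpha}$.

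The factor $\log d$ between Theorem 1(a) and (1) remains open.

### Method

We move a Haar-rotated spectrum along a path that preserves $k\approx\log d$ moments. An exact identity turns the derivative of the transcript law into a derivative of order $k+1$ of the likelihood at a *fixed* state. At a fixed state, martingale inequalities handle adaptivity.

Moment matching is classical (see [WY16]), and our nodes are adapted from [Wan26a]. Yang [Yan26] uses moment-preserving paths of rotated matrices for nonadaptive linear sketches.

### Conventions

In lower bounds we fix the protocol's internal randomness. We write sums over transcripts $T$; for continuous POVMs these are integrals against the trace measures. The likelihood $\mathcal L_T(\rho)$ is a polynomial in $\rho$, which we extend to all complex matrices. For Haar-random $U$, set
$$P_x(T)=\mathbb E_U\mathcal L_T(U\operatorname{diag}(x)U^\dagger).$$
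Matrix units are written $E_{uw}$, and $\mathbb E_{b-1}$ is expectation given the rounds before round $b$.

We use the following consequence of the matrix Freedman inequality [Tro11]. Suppose adapted $q\times q$ matrices satisfy $0\preceq H_b\preceq RI$ and $\sum_b\mathbb E_{b-1}H_b\preceq\mu I$. Then for $p\ge\log(2q)$,
$$\Big(\mathbb E\Big\|\sum_b(H_b-\mathbb E_{b-1}H_b)\Big\|^p\Big)^{1/p}\le C\big(\sqrt{pR\mu}+pR\big).\tag{2}$$

## 2. A criterion for indistinguishability

### 2.1 The cycle identity

Let $f$ be an entire function on $d\times d$ matrices that is invariant under unitary conjugation. At $X=\operatorname{diag}(x)$, define for distinct indices
$$f[u_1,\dots,u_r]=D^rf(X)[E_{u_1u_2},E_{u_2u_3},\dots,E_{u_ru_1}].$$
In particular, $f[u]=\partial f/\partial x_u$. These derivatives are divided differences, as in the Daleckii–Krein formula for trace functions.

**Lemma 4.** For distinct $u_0,\dots,u_r$,
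$$f[u_0,\dots,u_{r-1}]-f[u_1,\dots,u_r]=(x_{u_0}-x_{u_r})\,f[u_0,\dots,u_r].$$

*Proof.* Invariance gives $Df(Y)[GY-YG]=0$ for skew-Hermitian $G$, hence for all $G$ by linearity. Take $G=E_{u_ru_0}$, and differentiate at $Y=X$ in the directions $A_j=E_{u_ju_{j+1}}$ for $0\le j<r$.

We have $GX-XG=(x_{u_0}-x_{u_r})G$. Among the products $GA_j$ and $A_jG$, the only nonzero ones are $GA_0=E_{u_ru_1}$ and $A_{r-1}G=E_{u_{r-1}u_0}$. These give the three terms. ∎

### 2.2 A norm on multilinear forms

For an $r$-linear form $\varphi$ on matrices, consider factorizations
$$\varphi(E_{u_1w_1},\dots,E_{u_rw_r})=V_1(u_1,w_1)\cdots V_r(u_r,w_r).$$
Here $V_j$ is a $d\times d$ block matrix whose blocks map a Hilbert space $\mathcal K_j$ to $\mathcal K_{j-1}$, and $\mathcal K_0=\mathcal K_r=\mathbb C$. The *Haagerup norm* $\|\varphi\|_h$ is the infimum of $\prod_j\|V_j\|$. We need three standard properties.

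**(H1)** The norm is submultiplicative for products of forms in disjoint sets of arguments, however those sets interleave. To see this, tensor the auxiliary spaces.

**(H2)** For Hermitian $H_j$ and $r\ge2$,
$$\Big\|\sum_j\pm\operatorname{tr}(H_j\,\cdot)^{\otimes r}\Big\|_h\le\Big\|\sum_jH_j^2\Big\|\max_j\|H_j\|^{r-2}.$$
Indeed, use the $H_j^{\mathsf T}$ to form a block row $V_1$, a block column $V_r$, and block diagonal middle factors.

**(H3)** Let $\varphi$ be symmetric and bilinear. Suppose it is real on Hermitian matrices, with $|\varphi(A,A)|\le\kappa\|A\|_F^2$ there. Then $\|\varphi\|_h\le\kappa d$. This follows by diagonalizing $\varphi$ and applying (H2), since an orthonormal Hermitian basis has $\sum H_j^2=dI$.

Let $|\varphi|_*$ be the infimum of $\|\varphi'\|_h$ over forms $\varphi'$ that agree with $\varphi$ whenever all arguments have zero diagonal. This seminorm also satisfies (H1).

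### 2.3 The criterion

Set $k=\lceil4\log d\rceil$ and $p=k+1$. A $C^1$ path $x(s)$, $s\in[0,1]$, of strictly positive probability vectors is *$(a,B)$-admissible* if:

1. a fixed set $\mathcal R$ of $\lceil d/4\rceil$ coordinates, the *reservoir*, has constant value $a$;
2. $\sum_ix_i^j$ is constant for $1\le j\le k$;
3. every nonconstant coordinate satisfies $|x_i-a|\le B$, $|\dot x_i|\le B$ and $x_i\ge a/d$.

Put $\beta=B/a$ and $z=200p\beta/d$. For $\rho=\operatorname{diag}x(s)$, define
$$S=\operatorname{diag}\big(\sqrt{\min\{x_u,a\}}\big),\qquad \Lambda(A)=\frac{\mathcal L_T(\rho+SAS)}{\mathcal L_T(\rho)},\qquad \kappa_r=D^r\log\Lambda(0).$$

**Proposition 5.** Let $\mathcal G$ be a set of transcripts. Suppose that for every $s$ and every unitary conjugate of the protocol, $(\mathbb E[\mathbf 1_{\mathcal G}|\kappa_r|_*^p])^{1/p}\le K_r$ when $T$ is generated from $\rho$. If
$$\sum_{r=1}^pK_rz^r/r!\le p,\tag{3}$$
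then $\sum_{T\in\mathcal G}|P_{x(0)}(T)-P_{x(1)}(T)|\le1/d$.

*Proof.* Apply Lemma 4 repeatedly to $f(Y)=\mathbb E_U\mathcal L_T(UYU^\dagger)$. For $i\notin\mathcal R$ and distinct $u_1,\dots,u_k\in\mathcal R$, we get
$$f[i]=\sum_{j=1}^k(x_i-a)^{j-1}f[u_1,\dots,u_j]+(x_i-a)^kf[i,u_1,\dots,u_k].$$
Multiply by $\dot x_i$ and sum over $i$. Condition 2 cancels the first $k$ terms, so
$$\frac{d}{ds}P_{x(s)}(T)=\sum_{i\notin\mathcal R}\dot x_i(x_i-a)^kf[i,u_1,\dots,u_k].\tag{4}$$

Choose $k$ disjoint classes in $\mathcal R$, each of size $\lfloor|\mathcal R|/k\rfloor$. Let $\mathcal U$ be the set of tuples with one index from each class, *in any order*. Then $|\mathcal U|\ge k!\,(d/8k)^k\ge(d/8e)^k$. Define
$$\Gamma_i=\sum_{u\in\mathcal U}D^p\Lambda(0)[E_{iu_1},E_{u_1u_2},\dots,E_{u_ki}].$$
The factors of $S$ multiply each of these derivatives by $a^k\min\{x_i,a\}\ge a^p/d$. Average (4) over $\mathcal U$, take absolute values inside $\mathbb E_U$, and sum over $T$. This gives
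$$\sum_{T\in\mathcal G}|P_{x(0)}(T)-P_{x(1)}(T)|\le d^3(8e\beta/d)^p\sup_{s,U,i}\mathbb E[\mathbf 1_{\mathcal G}|\Gamma_i|].\tag{5}$$

We claim that $|\Gamma_i|\le|D^p\Lambda(0)|_*$. All arguments in $\Gamma_i$ have zero diagonal, so take a factorization $V_1,\dots,V_p$ of any form that agrees with $D^p\Lambda(0)$ on such arguments. Give the classes independent uniform signs $\zeta_1,\dots,\zeta_k$. Let $Z$ be the diagonal matrix equal to $\zeta_j$ on class $j$ and zero elsewhere. Then
$$\Gamma_i=\mathbb E_\zeta\big[\zeta_1\cdots\zeta_k\,(V_1ZV_2Z\cdots ZV_p)_{ii}\big],$$
which proves the claim.

Finally, $D^p\Lambda(0)$ is the sum over set partitions $\pi$ of $\{1,\dots,p\}$ of $\prod_{J\in\pi}\kappa_{|J|}$. By (H1), Hölder's inequality and the exponential formula,
$$\mathbb E[\mathbf 1_{\mathcal G}|\Gamma_i|]\le\sum_\pi\prod_{J\in\pi}K_{|J|}\le p!\,z^{-p}\exp\Big(\sum_{r\le p}K_rz^r/r!\Big)\le(ep/z)^p.$$
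Thus (5) is at most $d^3(8e^2/200)^p\le d^3e^{-p}\le1/d$. ∎

### 2.4 Single-copy protocols

Let $Q=S\rho^{-1/2}$. This is a diagonal contraction with $Q\rho Q=S^2\preceq aI$. If round $b$ measures $t$ copies and produces the POVM element $M_b$, define the state
$$\omega_b=\frac{(\rho^{1/2})^{\otimes t}M_b(\rho^{1/2})^{\otimes t}}{\operatorname{tr}(M_b\rho^{\otimes t})}.$$
However the measurements are chosen,
$$\mathbb E_{b-1}\omega_b=\rho^{\otimes t},\qquad\Lambda(A)=\prod_b\operatorname{tr}\big(\omega_b(I+QAQ)^{\otimes t}\big).\tag{6}$$

**Proposition 6.** Suppose $\beta\le\log^3d$. Every single-copy protocol with $n\le c\,d^2a/(B^2k)$ has $\|P_{x(0)}-P_{x(1)}\|_1\le1/d$.

*Proof.* Put $H_b=Q\omega_bQ$. Then $0\preceq H_b\preceq I$, $\mathbb E_{b-1}H_b=S^2$, and
$$\log\Lambda(A)=\sum_b\log(1+\operatorname{tr}H_bA).$$
Since $S^2$ is diagonal, $|\kappa_1|_*\le\|\sum_b(H_b-S^2)\|$. For $r\ge2$, (H2) gives $|\kappa_r|_*\le(r-1)!\,\|\sum_bH_b\|$. By (2), we may take
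$$K_1=C(\sqrt{pna}+p),\qquad K_r=C(r-1)!\,(na+p).$$
Condition (3) holds once $z$ and $naz^2/p$ are small constants, which the hypotheses ensure. ∎

## 3. Hard paths and the proof of Theorem 1

Fix an integer $q\ge3$; constants in this section may depend on $q$. Let $y^0_1<\dots<y^0_{k+q}$ be the points
$$\tfrac1{q+1},\dots,\tfrac q{q+1},\;1^2,2^2,\dots,k^2.$$
For $M\ge k^{2q}$, put $m_j=\lceil M(y_j^0)^{1-q}\rceil$. Let $\delta_0=1/(10(q+1))$.

**Lemma 7.** There is a smooth path $y(s)$, $s\in[0,1]$, with $y(0)=y^0$ and $|\dot y_j|\le\delta_0$, such that:

1. $\sum_jm_jy_j^l$ is constant for $1\le l\le k$;
2. $\sum_jm_j(1+y_j)^{q-2}\le CM$;
3. $y_1(1)-y_1(0)\ge c$;
4. $\sum_jm_j\phi(y_j)$ changes by at least $cM$ in absolute value, both for $\phi(y)=y\log y$ and for $\phi(y)=y^\alpha$ with fixed noninteger $0<\alpha<q$.

*Proof.* Let $w_j(y)=y_j\prod_{l\ne j}\frac{y_l}{y_l-y_j}$. Partial fractions give
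$$\sum_j\frac{w_j}{y_j+u}=\prod_j(1+u/y_j)^{-1}.\tag{7}$$
Expanding at $u=\infty$ shows that $\sum_jw_jy_j^l=0$ for $0\le l\le k+q-2$.

At $y^0$ we have $|w_j|\le C(y_j^0)^{1-q}$. For the first $q$ nodes this follows from $\sum l^{-2}<\infty$. For a node $i^2$, the first $q$ factors contribute at most $Ci^{-2q}$, and the rest contribute
$$\prod_{l\le k,\ l\ne i}\frac{l^2}{|l^2-i^2|}=\frac{2\,(k!)^2}{(k-i)!\,(k+i)!}\le2.$$
The sums $\sum_l1/y_l^0$ and $\sum_{l\ne j}1/|y_l^0-y_j^0|$ are bounded uniformly in $j$ and $k$. Hence the bound on $w_j$ persists, with a larger $C$, on the box $\|y-y^0\|_\infty\le\delta_0$.

For a small constant $c_0$, the equation $\dot y_j=c_0Mw_j(y)/m_j$ therefore has a solution on $[0,1]$ with $|\dot y_j|\le\delta_0$. Along it,
$$\frac d{ds}\sum_jm_j\phi(y_j)=c_0M\sum_jw_j\phi'(y_j).$$
This gives item 1. Item 2 follows from $\sum1/y_j\le C$, and item 3 from $w_1\ge y_1$.

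For item 4, integrate (7) against $u^{\alpha-1}$:
$$\sum_jw_jy_j^{\alpha-1}=\frac{\sin\pi\alpha}{\pi}\int_0^\infty u^{\alpha-1}\prod_j(1+u/y_j)^{-1}du.$$
This holds for $0<\alpha<1$, and for $0<\alpha<k+q$ by analytic continuation. The integral is at least $c$, because $\sum1/y_j\le C$. So for noninteger $\alpha$ the sum has fixed sign and is bounded away from zero. Differentiating at $\alpha=1$ gives $\sum_jw_j\log y_j\le-c$. ∎

Take $M=c_1d$, with $c_1$ so small that $\sum m_j(1+y_j)\le d/100$. Below, $C_1$ is a large constant, and $\varepsilon_0$ is chosen after it.

**Proof of Theorem 1(a).** Take $q=3$ and $\eta=C_1\varepsilon$. Use the eigenvalues
$$\frac{1+(1\pm\eta\sqrt{y_j})^2}{d},$$
with multiplicity $m_j$ for each sign. Add a reservoir with $a=2/d$, and spread the remaining mass equally over the other coordinates.

Summing over the two signs removes odd powers of $\sqrt{y_j}$, so $k$ moments are preserved. The path is admissible with $B=C(\eta k+\eta^2k^2)/d$.

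To separate the endpoints, use the coordinate $\xi=dx-2=\pm2\eta\sqrt y+\eta^2y$. Let $\xi_*$ be its value for the plus sign at $y_1(1)$, so that $\xi_*\ge c\eta$. At $s=0$:

- every plus value is at distance at least $c\eta$ from $\xi_*$;
- a minus value is positive only if $y_j>4/\eta^2$, and such values have total multiplicity at most $C\eta^2M\le m_1/2$.

Consider the 1-Lipschitz tent function of $x$ with height $c\eta/d$, centered at $(2+\xi_*)/d$. Its sum over the spectrum increases by at least $c\eta m_1/(2d)$ from $s=0$ to $s=1$. This is a lower bound on the $\ell_1$ distance between the sorted spectra, and it exceeds $4\varepsilon$ when $C_1$ is large.

An estimator would therefore distinguish $P_{x(0)}$ from $P_{x(1)}$. Proposition 6 gives $n\ge cd^3/\big(k(\varepsilon k+\varepsilon^2k^2)^2\big)$. ∎

**Proof of Theorem 1(b).** Take $q=\lceil\alpha\rceil+2$ and $\theta=C_1\varepsilon^{1/\alpha}d^{-\gamma}\le d^{-\gamma}$. Use the eigenvalues $\theta y_j$ with multiplicities $m_j$, and a reservoir with $a=\min\{d^{-\gamma},\theta k^2\}$.

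If $\alpha\ge1$, spread the remaining mass equally over the other coordinates. If $\alpha<1$, set all but one of them to $a$, and put the remaining mass on the last. The path is admissible with $B=2\theta k^2$, and $\beta\le2k^2$.

For $\alpha\ne1$, we have $\sum x_i^\alpha\le Cd^{1-\alpha\gamma}$ along the path. By Lemma 7, this sum changes by at least $cC_1^\alpha\varepsilon d^{1-\alpha\gamma}$. For $\alpha=1$, the entropy changes by at least $c\theta M$, because $\sum m_jy_j$ is constant. In both cases $S_\alpha$ changes by more than $2\varepsilon$ when $C_1$ is large.

Proposition 6 gives $n\ge cd^2a/(\theta^2k^5)$, which is the stated bound. ∎

## 4. Joint measurements: proof of Theorem 2

### 4.1 States with small Young diagrams

Let $\mathcal H_\ell\subseteq(\mathbb C^d)^{\otimes t}$ be the sum of the Schur–Weyl components whose diagrams have at most $\ell$ rows and at most $\ell$ columns. Call a state *$\ell$-small* if it is supported there. By the branching rule, its marginals are $\ell$-small. So are the states of some copies conditioned on a measurement of the others.

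Write $A^{(i)}$ for $A$ acting on copy $i$, and $\widehat A=\sum_iA^{(i)}$. The *one-body matrix* $W$ of $\omega$ is defined by $\operatorname{tr}(WA)=\operatorname{tr}(\omega\widehat A)$. If $\omega$ is $\ell$-small, then $0\preceq W\preceq\ell I$, because every weight of an irreducible representation has entries at most the length of its first row.

The $r$th derivative of $\operatorname{tr}(\omega(I+A)^{\otimes t})$ at zero is
$$\mu_r(A_1,\dots,A_r)=\sum_{i_1,\dots,i_r\text{ distinct}}\operatorname{tr}\big(\omega A_1^{(i_1)}\cdots A_r^{(i_r)}\big).$$

**Lemma 8.** If $\omega$ is $\ell$-small, $t\le\ell^2$ and $r\le\ell$, then $\|\mu_r\|_h\le r!\,(2\ell)^r$.

*Proof.* Transposing each summand replaces $\omega$ by the $\ell$-small state $\omega^{\mathsf T}$, and each argument $E_{uw}$ by $E_{wu}$. By convexity, assume the state is pure.

Möbius inversion writes the sum over distinct indices as a combination of sums in which the indices are constant on the blocks of a partition. The absolute values of the coefficients add up to $r!$. Fix a partition, and fix the index of each nonsingleton block. There are at most $t\le\ell^2$ choices for each such block.

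The resulting form has a factorization with auxiliary spaces inside $(\mathbb C^d)^{\otimes t}$. Label the additional factor $\mathbb C^d$ by $0$. A position in a nonsingleton block contributes a transposition $(0\,i)$, which has norm one. A singleton contributes the Jucys–Murphy element $\sum_i(0\,i)$. Its eigenvalues are contents of added boxes, so its norm on $\mathbb C^d\otimes\mathcal H_m$ is at most $m$.

By the branching rule, an operator on one copy maps $\mathcal H_m$ into $\mathcal H_{m+1}$. We may thus restrict the auxiliary spaces to $\mathcal H_{2\ell}$. Each partition contributes at most $(2\ell)^r$. ∎

This bound is too weak for $r=2$. There we condition on a measurement of half the copies, in the spirit of correlation rounding. The measurement is a heterodyne analogue of the unbiased estimator in [PSW26].

**Lemma 9.** If $\omega$ is $\ell$-small, there is a random matrix $W'$ with $0\preceq W'\preceq2\ell I$ and $\mathbb EW'=W$ such that, for Hermitian $A$,
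$$\mu_2(A,A)=\mathbb E(\operatorname{tr}W'A)^2+v(A)-2\operatorname{tr}(WA^2).$$
Here $v$ is a quadratic form with $0\le v(A)\le10\ell\|A\|_F^2$.

*Proof.* We first construct a measurement on $\mathcal H_\ell$, for any number of copies, with a Hermitian outcome $Y$. For every $A$, the first and second moment operators of $\operatorname{tr}(YA)$ will be
$$\widehat A\qquad\text{and}\qquad\widehat A^{\,2}+\widehat{A^2}+\ell\operatorname{tr}(A^2)I.\tag{8}$$

Consider polynomials in the entries of $\bar Z$, where $Z\in\mathbb C^{d\times\ell}$, inside $L^2$ of the standard complex Gaussian measure. Let $U(d)$ act by $g(Z)\mapsto g(U^\dagger Z)$. By the Cauchy decomposition, this space contains every polynomial irreducible representation with at most $\ell$ rows. Embed $\mathcal H_\ell$ isometrically and equivariantly into a direct sum of copies of it. Measure $Z$, and output $Y=ZZ^\dagger-\ell I$.

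By equivariance, it suffices to check (8) for diagonal $A$. Both moment operators are then diagonal in the monomial basis, by phase invariance. In a monomial with exponents $n_{uj}$, the variables $|Z_{uj}|^2$ are independent Gamma variables with mean and variance $n_{uj}+1$. This proves (8).

Now choose a uniformly random subset $J$ of the copies, and apply this measurement to its complement. Let $W'$ be twice the one-body matrix of the conditional state on $J$. Then $\mathbb EW'=W$ and $0\preceq W'\preceq2\ell I$.

Let $v(A)$ be four times the expected variance of $\widehat A_J=\sum_{i\in J}A^{(i)}$ in that conditional state. The claimed identity follows from
$$4\,\mathbb E_J\operatorname{tr}(\omega\widehat A_J^{\,2})=\mu_2(A,A)+2\operatorname{tr}(WA^2).$$
A variance is at most the mean squared deviation from any number, in particular from $\operatorname{tr}(YA)$. So (8) gives
$$\tfrac14v(A)\le\mathbb E_J\operatorname{tr}\Big(\omega\big[(\widehat A_J-\widehat A_{J^c})^2+\widehat{A^2}_{J^c}\big]\Big)+\ell\operatorname{tr}A^2=\tfrac32\operatorname{tr}(WA^2)+\ell\operatorname{tr}A^2.$$
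Since $W\preceq\ell I$, the bound follows. ∎

### 4.2 Verifying the criterion

Let $L=\log(d/\varepsilon)$. In this subsection, $\lesssim$ hides a fixed power of $L$.

Use the spectrum path of Section 3, or the entropy path with $\alpha\ge1$ and $\varepsilon=\varepsilon_0$. In both cases,
$$1/d\le a\le2/d,\qquad x_{\max}\le L^3/d,\qquad\varepsilon\le\beta\lesssim\varepsilon.$$
It suffices to prove indistinguishability when
$$n\le\delta\,\frac{d^3}{\beta^2\sqrt t},\qquad\delta=L^{-C_2},\tag{9}$$
for a large constant $C_2$.

**Reductions.** We may assume $t\le n$. Merge consecutive rounds until they use between $t$ and $2t$ copies, and pad with unused copies. After changing $n$ and $t$ by constant factors, there are $n/t$ rounds of exactly $t\le2d^2$ copies.

Average each POVM over permutations of the copies, and refine it by the Schur–Weyl projectors. This loses no information. Each outcome now includes a diagram $\lambda$, and $\omega_b$ is supported in the corresponding component.

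Put $\ell=\lceil L^4\sqrt t\rceil$. Call a round *good* if $\lambda$ has at most $\ell$ rows and at most $\ell$ columns. Given the past, $\lambda$ is distributed as the RSK shape of $t$ independent letters drawn from $x$ (see [OW16]). Its first row and column are lengths of monotone subsequences.

The probability that $\ell$ given letters are weakly increasing is the complete symmetric polynomial $h_\ell(x)$. Its expansion in power sums gives $h_\ell(x)\le(1+\ell x_{\max})^\ell/\ell!$. By a union bound,
$$\Pr(\text{a round is not good}\mid\text{past})\le2\Big(\frac{e^2t(1+\ell x_{\max})}{\ell^2}\Big)^\ell\le2e^{-\ell}.\tag{10}$$
This is smaller than any fixed inverse power of $nd$. Let $\mathcal G$ be the set of transcripts in which all rounds are good. It has probability $1-o(1)$ at both endpoints.

Put $\sigma^2=\ell na$. From (9) and $t\le n$,
$$dz\lesssim1,\qquad\sigma z\lesssim\delta^{1/2},\qquad\ell z\lesssim\delta^{1/3},\qquad(n/t)(\ell z)^3\lesssim\delta.\tag{11}$$

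**First derivative.** Let $W_b$ be the one-body matrix of $\omega_b$. Put $H_b=QW_bQ$ in good rounds and $H_b=0$ otherwise. By (6) and (10), $\sum_b\mathbb E_{b-1}H_b\preceq naI$, and this sum is within distance $1$ of the diagonal matrix $nS^2$. Inequality (2) gives $K_1\lesssim\sigma+\ell$. It also gives
$$\ell\,\Big(\mathbb E\Big\|\sum_bH_b\Big\|^p\Big)^{1/p}\lesssim\sigma^2+\ell^2.\tag{12}$$

**Second derivative.** Work on the real space of Hermitian matrices with zero diagonal. In a good round, Lemma 9 gives
$$\mu_{2,b}(QAQ,QAQ)=g_b(A)+v_b(A)-h_b(A),$$
where $g_b,v_b,h_b$ are its three nonnegative quadratic forms, evaluated at $QAQ$. Set all three to zero in the other rounds.

By (6), the left side has conditional mean $t(t-1)(\operatorname{tr}S^2A)^2=0$ over all outcomes. Hence $e_b=\mathbb E_{b-1}(g_b+v_b-h_b)$ satisfies $|e_b(A)|\le2t^2e^{-\ell}\|A\|_F^2$. Also,
$$\mathbb E_{b-1}h_b(A)\le2t\operatorname{tr}\big(\rho(QAQ)^2\big)\le2ta\|A\|_F^2.$$
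Since $g_b\ge0$, it follows that $\mathbb E_{b-1}v_b(A)\le3ta\|A\|_F^2$.

On $\mathcal G$ we have
$$\kappa_2=\sum_b\Big[(g_b-\mathbb E_{b-1}g_b)+(v_b-\mathbb E_{b-1}v_b)-(h_b-\mathbb E_{b-1}h_b)+e_b-\operatorname{tr}(H_b\,\cdot)^{\otimes2}\Big].$$
We bound the terms separately.

- Since $(QW'Q)^2\preceq2\ell\,QW'Q$, property (H2) bounds the $g$ terms and the last term together by $3\ell\|\sum H_b\|+2\ell na$. This is controlled by (12).
- View $v_b$ and $h_b$ as positive operators of norm at most $10\ell$ on a space of dimension less than $d^2$. By (2) and (H3), their centered sums contribute $\lesssim d(\sigma+\ell)$.
- The $e_b$ contribute at most $1$.

Therefore $K_2\lesssim\sigma^2+\ell^2+d(\sigma+\ell)$.

**Higher derivatives.** By Lemma 8 and (H1), the $r$th derivative of the logarithm of one good factor in (6) has norm at most
$$r!\,[u^r]\Big(-\log\Big(1-\sum_{j\ge1}(2\ell u)^j\Big)\Big)\le r!\,(4\ell)^r.$$
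So we may take $K_r=(n/t)\,r!\,(4\ell)^r$ for $3\le r\le p$.

By (11), $\sum_{r\le p}K_rz^r/r!\lesssim\delta^{1/3}$. For large $C_2$, condition (3) holds, and Proposition 5 proves Theorem 2. ∎

## 5. Integer orders: proof of Theorem 3

### 5.1 Upper bound

Measuring a copy with the uniform POVM gives a unit vector $v$ and the unbiased estimate $(d+1)vv^\dagger-I$. Let $\hat\rho_1,\dots,\hat\rho_{\alpha-1}$ be independent averages of $n$ such estimates each. Their errors $N_j=\hat\rho_j-\rho$ satisfy $\mathbb E|\operatorname{tr}AN_j|^2\le3\|A\|_F^2/n$ [HKP20]. Summing over entries gives $\mathbb E\|AN_jA'\|_F^2\le3\|A\|_F^2\|A'\|_F^2/n$.

Put $Y=\hat\rho_1\cdots\hat\rho_{\alpha-1}$. Measure the observable $(Y+Y^\dagger)/2$ on $n$ fresh copies, and average the results.

Write $F_b=\operatorname{tr}\rho^b$, with $F_0=d$. The estimator is unbiased for $F_\alpha$. Since $Y^\dagger$ has the same law as $Y$, its variance is at most
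$$\mathbb E|\operatorname{tr}\rho Y-F_\alpha|^2+\tfrac1n\mathbb E\|\rho^{1/2}Y\|_F^2.$$
Expand $\hat\rho_j=\rho+N_j$, apply the two error bounds, and use $F_{b+1}\le F_b$. Up to constants, the variance is bounded by $d^{\alpha-1}/n^\alpha$ plus a bounded number of terms
$$n^{-j}F_{b_1}\cdots F_{b_j},\qquad1\le j\le\alpha-1,\quad b_i\ge0,\quad\sum_ib_i=2(\alpha-j).$$
We have $F_b\le d^{(1-b/\alpha)_+}F_\alpha^{b/\alpha}$ and $F_\alpha\ge d^{1-\alpha}$. Also, $\sum_i(1-b_i/\alpha)_+\le j-\min\{1,2-2j/\alpha\}$. Therefore
$$\frac{\operatorname{Var}}{F_\alpha^2}\le C\Big(\frac{d^3}n\Big)^\alpha d^{-3}+C\sum_{j=1}^{\alpha-1}\Big(\frac{d^3}n\Big)^jd^{-\min\{2,\,1+2j/\alpha\}}.$$

When $d^3/n=(\varepsilon d)^{2/(\alpha-1)}$, each term is $O(\varepsilon^2)$:

- For the first term, use $2\alpha/(\alpha-1)\le3$.
- For $2j\ge\alpha$, use $j\le\alpha-1$.
- For $2j<\alpha$, the claim holds at $\varepsilon=d^{-1/2}$ because $j/(\alpha-1)\le2j/\alpha$, and the ratio to $\varepsilon^2$ decreases in $\varepsilon$.

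Increasing $n$ by a constant factor and applying Chebyshev's inequality proves the upper bound.

### 5.2 Lower bound

Let $n=\lfloor c_2d^3(\varepsilon d)^{-2/(\alpha-1)}\rfloor$ for a small constant $c_2$. Then $d^{3/2}\le n\le d^3$.

**The ensembles.** For $|s|\le1/2$, let $x_1(s),\dots,x_\alpha(s)\in[-1,1]$ be the distinct roots of $T_\alpha(x)=s$, where $T_\alpha$ is the Chebyshev polynomial. Then
$$\dot x_j=\frac{2^{1-\alpha}}{\prod_{l\ne j}(x_j-x_l)}.$$
The roots sum to zero, and their power sums of degree less than $\alpha$ are constant. The power sum of degree $\alpha$ has derivative $\alpha2^{1-\alpha}$.

Put $m=\lfloor d/\alpha\rfloor$ and $h=(C_1\varepsilon)^{1/\alpha}\le1/4$. Let $X_s$ be diagonal, with each entry $hx_j(s)$ repeated $m$ times and the other entries zero. Let $G$ be an isotropic Gaussian traceless Hermitian matrix with coordinate variance $\tau^2=1/(100d)$. Set
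$$H=UX_sU^\dagger+G,\qquad\rho=(I+H)/d.$$
With probability $1-o(1)$ we have $\|H\|\le1/2$, and $\rho$ is a state.

The mean of $\operatorname{tr}(I+H)^\alpha$ is $\operatorname{tr}X_s^\alpha$ plus a polynomial in the lower power sums of $X_s$. It therefore changes by at least $cC_1\varepsilon d$ between $s=\pm1/2$. The variance is $O(1)$ by the Gaussian Poincaré inequality, and the trace is $\Theta(d)$ when $\|H\|\le1/2$. For large $C_1$, an entropy estimator thus distinguishes the two ensembles with probability $2/3-o(1)$.

**Reduction to Gaussian queries.** A *query* at a unit vector $v$ returns $v^\dagger Hv$ plus independent standard Gaussian noise. We simulate the protocol by adaptive queries that always satisfy
$$\sum_bv_bv_b^\dagger\preceq\sigma^2I,\qquad\sigma^2=Cn/d.\tag{13}$$

Refine each POVM to rank one. Its outcome law is $(1+v^\dagger Hv)\,\nu(dv)$, where $\nu$ is a known probability measure with $\mathbb E_\nu vv^\dagger=I/d$. To sample from it, propose $v\sim\nu$ and accept with probability $(1+v^\dagger Hv)/2$. With probability $1-o(1)$, a total of $3n$ proposals suffices.

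The sign of a query is a coin with bias $\Phi(v^\dagger Hv)$, where $\Phi$ is the normal distribution function. Nacu and Peres [NP05] proved the following. If $g$ is real analytic on a closed subinterval of $(0,1)$, with values in $(0,1)$, then a $g(u)$-coin can be simulated exactly from $u$-coins for $u$ in that interval. The number of tosses has a uniform exponential tail.

Apply this with $g=(1+\Phi^{-1})/2$. Each proposal then uses $O(1)$ queries in conditional expectation. With probability $1-o(1)$, none uses more than $C\log n$. After truncating there, (2) shows that (13) holds with probability $1-o(1)$. We abort before any violation of (13).

It remains to show that queries obeying (13) cannot distinguish the ensembles. Fix their internal randomness, and pad with zero queries to a fixed length.

**Integrating out $G$.** Let $A_b$ be the traceless part of $v_bv_b^\dagger$. On the Euclidean space of traceless Hermitian matrices, put
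$$J_b=\sum_{j\le b}A_j\otimes A_j,\qquad\Sigma_b=(\tau^{-2}I+J_b)^{-1},\qquad\Delta_b=\frac{\Sigma_{b-1}A_b}{\tau^2\sqrt{1+\langle A_b,\Sigma_{b-1}A_b\rangle}}.$$
Fix $X=UX_sU^\dagger$. By Gaussian conditioning, observation $b$ equals $\operatorname{tr}(\Delta_bX)+\xi_b$ after a predictable affine transformation that does not depend on $X$. The $\xi_b$ are independent standard Gaussians.

Write $J$ for the final value of $J_b$. The Sherman–Morrison formula gives $\sum_b\Delta_b\otimes\Delta_b=J(I+\tau^2J)^{-1}$. This operator is at most $\tau^{-2}I$ and at most $J$. Hence
$$\sum_b\Delta_b\otimes\Delta_b\preceq\tau^{-2}I,\qquad\sum_b\Delta_b^2\preceq\sum_bA_b^2\preceq2\sigma^2I.\tag{14}$$

Introduce independent standard Gaussians $\xi_b'$, and set $\zeta_b=\xi_b+i\xi_b'$ and $Z=\sum_b\zeta_b\Delta_b$. The likelihood, with $G$ integrated out, satisfies
$$\frac{\mathcal L_T(X+A)}{\mathcal L_T(X)}=\exp\sum_b\Big(\xi_b\operatorname{tr}\Delta_bA-\tfrac12(\operatorname{tr}\Delta_bA)^2\Big)=\mathbb E_{\xi'}e^{\operatorname{tr}ZA}.$$

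Let $f$ be the Haar average of $\mathcal L_T$, and let $P_s(T)=f(X_s)$. Choose one index $u_j$ from each of the $\alpha$ blocks of $X_s$. By Lemma 4, $f[u_1,\dots,u_\alpha]$ is the divided difference of the values $f[u_j]$ at the nodes $hx_j$. The formula for $\dot x_j$ thus gives
$$\frac d{ds}P_s(T)=2^{1-\alpha}mh^\alpha f[u_1,\dots,u_\alpha].$$
Averaging over the $m^\alpha$ choices of indices,
$$\|P_{1/2}-P_{-1/2}\|_1\le C\varepsilon d^{1-\alpha}\sup_{s,U}\mathbb E|\Psi(Z)|,\qquad\Psi(Z)=\operatorname{tr}(\Pi_\alpha Z\cdots\Pi_1Z),\tag{15}$$
where the $\Pi_j$ project onto the rotated blocks.

**Bounding $\Psi$.** Let $Z_b$ be the partial sums of $Z$. Every holomorphic polynomial in $Z_b$ is a martingale, because $\zeta_b$ is rotation invariant. For a polynomial $g$ in one variable, orthogonality of monomials gives $\mathbb E|g(\zeta)-g(0)|^2\le2\,\mathbb E|g'(\zeta)|^2$. Therefore
$$\mathbb E|\Psi(Z)|^2\le2\sum_b\mathbb E\big|D\Psi(Z_b)[\Delta_b]\big|^2\le2\sum_b\mathbb E\big|D\Psi(Z)[\Delta_b]\big|^2\le2\tau^{-2}\,\mathbb E\|\nabla\Psi(Z)\|_F^2.$$
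The second step is conditional Jensen for the martingale $D\Psi(Z_b)$. The third uses (14).

Hölder's inequality for Schatten norms gives $\|\nabla\Psi(Z)\|_F\le\alpha\|Z\|_{2\alpha-2}^{\alpha-1}$. For real $u$, the process
$$\operatorname{tr}\exp\sum_{j\le b}\big(u\xi_j\Delta_j-u^2\Delta_j^2/2\big)$$
is a supermartingale [Tro11]. With (14), this gives $\mathbb E\operatorname{tr}\exp(\pm\sum_b\xi_b\Delta_b/\sigma)\le ed$. The same holds with $\xi'$ in place of $\xi$. Hence $\mathbb E\|Z\|_{2\alpha-2}^{2\alpha-2}\le Cd\sigma^{2\alpha-2}$, and so $\mathbb E|\Psi(Z)|\le Cd\sigma^{\alpha-1}$.

Substituting into (15),
$$\|P_{1/2}-P_{-1/2}\|_1\le C\varepsilon d\,(n/d^3)^{(\alpha-1)/2}\le Cc_2^{(\alpha-1)/2}.$$
For small $c_2$, this contradicts the distinguishing probability $2/3-o(1)$. ∎
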